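\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{thm}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Consequence}
\newtheorem{notation}[thm]{Notation}

\title[Moduli spaces not uniformized by bounded domains]{Moduli spaces of canonically polarized manifolds that are not uniformized by bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

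\begin{document}

\begin{abstract}
Let $\sM$ be a connected component of the moduli stack of canonically polarized complex manifolds of dimension $n$. If $n=1$, a theorem of Bers identifies the universal cover of $\sM$ with a bounded domain. Starting with the work of Viehweg and Zuo, many hyperbolicity properties of moduli of curves have been extended to all $n$. We show that the theorem of Bers itself fails for every $n\geq 6$. More precisely, we find a smooth component whose fundamental group has infinite centre, and whose universal cover is Stein and Kobayashi hyperbolic, but not Carath\'eodory hyperbolic. The cause is a degeneration along a curve of positive self-intersection.

As an application, no period map on any finite \'etale cover of this component is proper.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main result}

\subsection{Introduction}

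Let $f^\circ:X^\circ\to Y^\circ$ be a smooth family of canonically polarized manifolds. Write the base as $Y^\circ=Y\setminus D$, with $Y$ smooth and projective and $D$ a simple normal crossing divisor. If the fibres vary, the geometry of $Y^\circ$ is severely restricted.

\begin{thm}[Hyperbolicity of moduli, \cite{VZ02,CP19,TY15}]\label{thm:known}
If the moduli map is generically finite, then some symmetric power of $\Omega^1_Y(\log D)$ contains a big invertible sheaf, and $K_Y+D$ is big. If the Kodaira--Spencer map is everywhere injective, then $Y^\circ$ is Kobayashi hyperbolic. \qed
\end{thm}

Jabbusch and Kebekus \cite{JK11} located the symmetric differentials of Viehweg and Zuo among those that come from the coarse moduli space, and deduced that families over special surfaces are isotrivial. Taji \cite{Taj16} proved isotriviality over all special bases, as conjectured by Campana. A version of the bigness statement for stacks is given in \cite{CMZ26}.

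These results all say that moduli spaces behave like quotients of bounded domains. For curves this is literally true: the universal cover of the stack $\sM_g$ is Teichm\"uller space, which is a bounded domain by Bers \cite{Ber60}. One would like to know whether smooth components of the moduli stack can be uniformized in this way in higher dimensions, or at least whether their universal covers are \emph{Carath\'eodory hyperbolic}, in the sense that bounded holomorphic functions separate points. This property is stronger than Kobayashi hyperbolicity. By a theorem of Lin \cite{Lin88}, it would make all families in the component isotrivial over bases with abelian fundamental group, such as complements of normal crossing divisors in $\bP^N$, $N\geq2$. Isotriviality over these complements is a problem raised in the introduction of \cite{VZ02}.

We show that such a uniformization does not exist in general. All varieties are defined over $\bC$, and fundamental groups and universal covers of moduli spaces are those of the stack.

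\subsection{Statement of the main result}

The example is easy to write down.

\begin{notation}\label{not:intro}
Let $G=\Gr(2,5)\subset\bP^9$ be the Grassmannian in its Pl\"ucker embedding, and set $R_j:=H^0(G,\sO_G(j))$. Fix a number $k\geq7$, set $d:=2k$, and let $R^\circ\subset R_d$ be the set of forms with smooth zero divisor. Given $F\in R^\circ$, let $X_F\to G$ be the double cover with equation $y^2=F$. This is a canonically polarized sixfold.
\end{notation}

\begin{thm}[Failure of bounded uniformization]\label{thm:main}
If $k$ is sufficiently large, the following holds.
\begin{enumerate}
\item The manifolds $X_F$ form a connected component $\sM$ of the moduli stack of canonically polarized manifolds. It has a finite \'etale cover by a smooth affine variety. Its universal cover $\sT$ is a Kobayashi hyperbolic Stein manifold.
\item The centre of $\pi_1(\sM)$ contains an element $w$ of infinite order.
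\item All orbits of $w$ on $\sT$ are infinite, and every bounded holomorphic function on $\sT$ is constant on each of them.
\end{enumerate}
In particular, $\sT$ is not Carath\'eodory hyperbolic. It has no holomorphic map with finite fibres to a bounded domain, not even to one in a Banach space.
\end{thm}

Corollary~\ref{cor:alln} extends the conclusion to all fibre dimensions $n\geq 6$. The element $w$ is a loop around the line $W$ of the next theorem.

\begin{thm}[Degeneration along a positive curve]\label{thm:line}
There exist a line $W\subset\bP^2$, a curve $\Delta\subset\bP^2$ that meets $W$ transversally in smooth points, and a flat projective family $f:X\to\bP^2$ with the following properties.
\begin{enumerate}
\item Over $Y^\circ:=\bP^2\setminus(W\cup\Delta)$, the family is smooth. It defines a quasi-finite map $Y^\circ\to\sM$ which is surjective on fundamental groups.
\item Every fibre over $W$ is singular, with canonical singularities and ample canonical class.
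\end{enumerate}
\end{thm}

\begin{rem}
Nothing like this happens for curves. A power of the loop around $W$ would act as a non-trivial product of disjoint Dehn twists that commutes with the whole monodromy group. But the monodromy group of a non-isotrivial family of curves is irreducible, \cite{Shi97}.
\end{rem}

\begin{rem}[What remains open]
We do not settle the problem of Viehweg and Zuo mentioned above: nothing is claimed about the singularities of $\Delta$ away from $W$. Nor do we decide whether bounded holomorphic functions separate tangent vectors of $\sT$. Finally, we do not know the image of $w$ in the smooth or the symplectic mapping class group of $X_F$. Theorem~\ref{thm:main} concerns the universal cover, and not the intermediate covers defined by such markings.
\end{rem}

\subsection{Outline of the paper}

Section~\ref{sec:review} recalls the relevant properties of $G$ and identifies the component $\sM$. The essential property is that the dual variety of $G$ has codimension three; its topological consequences have been studied by Biran and Jerby \cite{BJ13}. Both theorems are shown in Section~\ref{sec:proof}. The loop $w$ is central by an argument of Zariski and Nori \cite{Nor83}. We detect it by comparing the signatures of two Lefschetz pencils, in the spirit of Kuno's work on Meyer functions \cite{Kun11}. The step from central elements to bounded functions is a case of Lin's theorem \cite{Lin88}, for which we include a direct proof. Section~\ref{sec:appl} contains the applications to higher dimensions and to period maps.

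\section{Review of the Grassmannian and its double covers}\label{sec:review}

\subsection{Setup of notation}

Set $V:=\wedge^2\bC^5$, so that $G$ lies in the space $\bP(V)$ of lines in $V$. Let $H$ be the hyperplane class. Recall that
$$
\dim G=6,\quad H^6=5,\quad c_1(G)=5H,\quad \Aut(G)=\PGL_5,\quad H^1(G,T_G)=0.
$$
The discriminant $R_d\setminus R^\circ$ is an irreducible hypersurface.

\subsection{A pencil without singular members}

Linear forms $l\in V^*$ are skew forms on $\bC^5$. The tangent space to the affine cone over $G$ at $u\wedge v$ is $\langle u,v\rangle\wedge\bC^5$. The hyperplane section $G\cap\{l=0\}$ is therefore singular at $[u\wedge v]$ exactly if $u$ and $v$ lie in the kernel of $l$. In particular, it is smooth if $l\wedge l\neq0$. With $e_1,\dots,e_5$ a basis of $(\bC^5)^*$, we fix
$$
l_1:=e_1\wedge e_2+e_3\wedge e_4,\qquad l_2:=e_2\wedge e_3+e_4\wedge e_5 .
$$
The square of $sl_1+tl_2$ is $2(s^2e_{1234}+st\,e_{1245}+t^2e_{2345})$, which vanishes only for $s=t=0$.

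\begin{con}\label{con:pencil}
Every member of the pencil spanned by $l_1$ and $l_2$ on $G$ is smooth. Its base locus is thus smooth of codimension two, and the map $[l_1:l_2]$ to $\bP^1$ is a submersion away from the base locus.
\end{con}

\subsection{Invariants of Lefschetz pencils}

We call a pencil of hypersurfaces a \emph{Lefschetz pencil} if its base scheme is smooth of codimension two, and if each singular member has just one singular point, which is an ordinary double point. We write $\sigma$ for the signature and $L$ for Hirzebruch's $L$-class.

\begin{fact}\label{fact:pencil}
Consider a Lefschetz pencil of divisors of class $A$ on a smooth projective sixfold $P$. Let $N\to\bP^1$ be its total space and $\delta$ the number of singular members. Then
$$
\delta=\int_P\frac{c(P)}{(1+A)^2}\qquad\text{and}\qquad \sigma(N)=\int_P L(P)\,(1-\tanh^2A).
$$
\end{fact}

\begin{proof}
The manifold $N$ is the blow-up of $P$ along the base locus $Z$. Comparing Euler characteristics gives $\delta=e(P)-2e(P_t)+e(Z)$, where $P_t$ is a smooth member. Also, $\sigma(N)=\sigma(P)-\sigma(Z)$. Both formulas now follow from adjunction and the signature theorem.
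\end{proof}

\begin{rem}[Critical values]\label{rem:crit}
Let $\{g_a=0\}$ be a holomorphic family of hypersurfaces in a compact manifold, where $a$ ranges over a manifold. Suppose that the only singular point of $\{g_0=0\}$ is an ordinary double point $x$. For $a$ near $0$, a local equation $g_a$ has a unique critical point near $x$. Its critical value $c(a)$ is holomorphic in $a$, and vanishes exactly for the singular members. The differential of $c$ at $0$ is that of $a\mapsto g_a(x)$.

In particular, if a one-parameter family of forms in $R_d$ has smooth total space, then it meets the discriminant transversally at each member that has a single ordinary double point.
\end{rem}

\subsection{The moduli component}

Let $\Gamma$ be the group of automorphisms of $G$ together with a lift to $\sO_G(k)$. It is a connected reductive group, sitting in an extension
$$
1\to\bC^*\to\Gamma\to\PGL_5\to1.
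$$
It acts on $R_d$, and the subgroup $\bC^*$ acts by squares of scalars.

\begin{prop}\label{prop:component}
The stack $\sM:=[R^\circ/\Gamma]$ is a connected component of the moduli stack of canonically polarized manifolds, and assertion (1) of Theorem~\ref{thm:main} holds.
\end{prop}

\begin{proof}
Let $\pi:X_F\to G$ be the cover and $D_F$ its branch divisor. We have $K_{X_F}=(k-5)\pi^*H$ and $H^0(X_F,K_{X_F})\cong R_{k-5}$. The canonical map is therefore $\pi$, followed by an embedding of $G$. It follows that isomorphisms $X_F\cong X_{F'}$ correspond bijectively to elements of $\Gamma$ that carry $F$ to $F'$.

To see that $\sM$ is open, use the eigenspace decomposition
$$
\pi_*T_{X_F}=T_G(-\log D_F)\oplus T_G(-k),
$$
which follows from \cite[Lem.~3.16]{EV92}. The group $H^1(G,T_G(-k))$ is dual to $H^5(G,\Omega^1_G(k-5))$. This vanishes by Bott's theorem, because the irreducible homogeneous bundle $\Omega_G^1(k-5)$ has sections for $k\geq7$. The Kodaira--Spencer map of the family over $R^\circ$ is thus the composition
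$$
R_d\to H^0\bigl(D_F,\sO_{D_F}(d)\bigr)\to H^1\bigl(G,T_G(-\log D_F)\bigr)=H^1(X_F,T_{X_F}).
$$
Both arrows are surjective, since $H^1(G,\sO_G)=H^1(G,T_G)=0$. The map from $\sM$ to the moduli stack is therefore smooth. By the first paragraph it is an open immersion.

To see that $\sM$ is closed, consider a smooth family of canonically polarized manifolds over a smooth pointed curve, with all fibres except possibly $X_0$ in $\sM$. The moduli stack is separated, so the covering involution extends to the whole family. Its fixed locus is smooth and proper over the curve, and hence cuts out a smooth divisor in every fibre. The quotient is then a smooth projective family with general fibre $G$. Irreducible Hermitian symmetric spaces of compact type are rigid under such specializations, \cite{HM98}, so the central fibre is $G$ as well. Thus $X_0$ is a double cover of $G$, branched along a smooth divisor of class $dH$.

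Finally, an automorphism of $X_F$ that acts trivially on $H^0(X_F,K_{X_F})$ acts trivially on $G$. It is then the identity, because the covering involution acts on holomorphic $6$-forms by $-1$. The finite group $\Aut(X_F)$ therefore acts faithfully on $H^6(X_F,\bZ)/\text{torsion}$, and hence on its reduction modulo $3$. Trivializing this local system gives a finite \'etale cover of $\sM$ without stabilizers. The coarse space $R^\circ/\Gamma$ is affine, so the cover is a smooth affine variety. It is Kobayashi hyperbolic by Theorem~\ref{thm:known}. Being Stein and being Kobayashi hyperbolic both pass to covering spaces.
\end{proof}

\begin{con}\label{con:kernel}
Let $\zeta\in\pi_1(R^\circ)$ be the central element given by the loop $\theta\mapsto e^{i\theta}F$. We have an exact sequence
$$
\pi_1(\Gamma)\to\pi_1(R^\circ)\to\pi_1(\sM)\to1.
$$
Since $\pi_1(\PGL_5)=\bZ/5$, the fifth power of any element in the kernel of $\pi_1(R^\circ)\to\pi_1(\sM)$ is a power of $\zeta$.
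\end{con}

\section{Proof of Theorems~\ref*{thm:main} and \ref*{thm:line}}\label{sec:proof}

\subsection{Setup and assumptions}

Let $C\subset\bP(V\oplus\bC)$ be the projective cone over $G$, with vertex $o$, and let $z$ be the additional coordinate. The smooth sevenfold $C\setminus\{o\}$ is the total space of $\sO_G(1)$. Choose a general element
$$
\Phi=\sum_{j=0}^dF_j\,z^{d-j}\ \in\ B:=\bigoplus_{j=0}^dR_j\,z^{d-j}.
$$
Its zero set $S\subset C$ is a smooth sixfold that avoids $o$. The projection $S\to G$ is finite of degree $d$.

For $a=[a_0:a_1:a_2]\in\bP^2$, consider the hyperplane
$$
H_a:=\{a_0z=a_1l_1+a_2l_2\}.
$$
It contains $o$ exactly if $a$ lies on the line $W:=\{a_0=0\}$. Let $\Delta\subset\bP^2$ be the set of points $a$ for which $S\cap H_a$ is singular, and set $Y^\circ:=\bP^2\setminus(W\cup\Delta)$.

If $a=[1:a_1:a_2]$, then projection from $o$ identifies $C\cap H_a$ with $G$. It identifies $S\cap H_a$ with the zero divisor of
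$$
\varphi(a):=\sum_{j=0}^d F_j\cdot(a_1l_1+a_2l_2)^{d-j}\in R_d.
$$
This defines a morphism $\varphi=\varphi_\Phi:\bC^2\to R_d$ with $\varphi^{-1}(R^\circ)=Y^\circ$.

\subsection{The discriminant near $\boldsymbol W$}

\begin{lem}\label{lem:trans}
The hyperplanes $H_a$ with $a\in W$ cut out a Lefschetz pencil on $S$. The curve $\Delta$ meets $W$ transversally in smooth points.
\end{lem}

\begin{proof}
By Consequence~\ref{con:pencil}, the set $\{l_1=l_2=0\}$ is smooth of codimension two in $C\setminus\{o\}$. By Bertini's theorem, $S$ meets it transversally. On its complement, $[l_1:l_2]$ is a submersion with six-dimensional fibres. A point $x$ of the complement is a singular point of a member of the pencil exactly if the restriction of $\Phi$ to the fibre through $x$ has vanishing $1$-jet at $x$.

Since $d\geq3$, the space $B$ generates $2$-jets at any point, and $1$-jets at any two distinct points. Having a singular point with degenerate Hessian at $x$ is thus a condition of codimension $8$ on $\Phi$, while $x$ varies in dimension $7$. Being singular at two given points of one fibre is a condition of codimension $14$, while such pairs vary in dimension $13$. A general $\Phi$ satisfies neither condition anywhere. This proves the first claim.

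For $a\in W\cap\Delta$, the singular point $x$ of $S\cap H_a$ is not a base point of the pencil. The critical value of Remark~\ref{rem:crit} therefore has non-zero derivative along $W$, and the second claim follows.
\end{proof}

\subsection{Construction of a central element}

\begin{lem}\label{lem:central}
The class of a small loop around $W$ is central in $\pi_1(Y^\circ)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:trans}, the line $W$ has a tubular neighbourhood $U$ that meets $\Delta$ in finitely many fibres of $U\to W$. Then $U\cap Y^\circ$ is an oriented bundle of punctured discs over $W\setminus\Delta$, and the class of the fibre is central in $\pi_1(U\cap Y^\circ)$. All lines close to $W$ lie in $U$, so $U$ contains a general line $\ell$. By the Zariski--Lefschetz theorem, $\pi_1(\ell\cap Y^\circ)$ surjects onto $\pi_1(Y^\circ)$. Hence so does $\pi_1(U\cap Y^\circ)$.
\end{proof}

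To pass from $Y^\circ$ to the whole moduli space, we use the following result.

\begin{fact}[{\cite[Lem.~1.5(C)]{Nor83}}]\label{fact:nori}
Let $T\to B$ be a dominant morphism of smooth connected varieties whose general fibre $T_b$ is connected. Suppose that all fibres outside a subset of codimension two in $B$ have a smooth point. Then $\pi_1(T_b)\to\pi_1(T)\to\pi_1(B)\to1$ is exact. \qed
\end{fact}

\begin{lem}\label{lem:onto}
The map $\varphi_*:\pi_1(Y^\circ)\to\pi_1(R^\circ)$ is surjective.
\end{lem}

\begin{proof}
Let $\Phi$ vary, and consider
$$
T:=\{(\Phi,a)\in B\times\bC^2\mid\varphi_\Phi(a)\in R^\circ\}.
$$
The coefficient $F_d$ is determined by $\varphi_\Phi(a)$, by $a$ and by the other coefficients. Thus $T$ is the product of $R^\circ$ with an affine space, and $\pi_1(T)=\pi_1(R^\circ)$.

The fibres of $T\to B$ are Zariski-open subsets of $\bC^2$, and the general one is $Y^\circ$. A fibre is empty only if both $\varphi_\Phi(0,0)$ and $\varphi_\Phi(1,0)$ lie in the discriminant. Each of these conditions defines an irreducible hypersurface in $B$, and the two hypersurfaces are different. Indeed, take $F\in R^\circ$ and a point $x\in G$ with $l_1(x)\neq0$. Choose $Q\in R_{d-1}$ such that $F+l_1Q$ has vanishing $1$-jet at $x$. Then $\Phi=F+Qz$ lies in the second hypersurface but not in the first.

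Fact~\ref{fact:nori} therefore applies. Since $B$ is simply connected, the lemma follows.
\end{proof}

\begin{notation}
Let $w\in\pi_1(R^\circ)$ be the image of the positively oriented loop around $W$. By Lemmas~\ref{lem:central} and \ref{lem:onto}, it is central. We use the same letter for its image in $\pi_1(\sM)$, which is central as well.
\end{notation}

\subsection{Reduction to a comparison of two pencils}

We describe $\zeta$ and $w^{-1}$ as loops at infinity of two Lefschetz pencils.

The first is a general pencil in $|\sO_G(d)|$, with total space $N_1\to\bP^1$. Over $\bC\subset\bP^1$, it is given by an affine linear map $\psi_1:\bC\to R_d$, $t\mapsto F+tF'$. The image under $\psi_1$ of a large counterclockwise circle is freely homotopic to $\zeta$ in $R^\circ$.

The second is the pencil of sections $S\cap H_a$, where $a$ ranges over a general line $\ell\subset\bP^2$. This is a Lefschetz pencil by Lemma~\ref{lem:trans}, since the Lefschetz condition is open. Let $N_2\to\ell$ be its total space, and identify $\ell$ with $\bP^1$ so that $\ell\cap W=\{\infty\}$. Over $\bC$, the family $N_2$ is the family of divisors in $G$ given by $\psi_2:=\varphi|_{\ell\setminus W}$. The image under $\psi_2$ of a large counterclockwise circle is freely homotopic to $w^{-1}$.

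Note that both $N_1$ and $N_2$ have a \emph{smooth} fibre over $\infty$. For $N_2$, this holds because $\ell\cap W$ does not lie on $\Delta$. Let $\delta_i>0$ be the number of singular fibres of $N_i$, and set $\sigma_i:=\sigma(N_i)$.

\begin{prop}[Comparison of the two pencils]\label{prop:compare}
If $w$ has finite order in $\pi_1(\sM)$, then $\delta_1\sigma_2=\delta_2\sigma_1$.
\end{prop}

\begin{proof}
By Consequence~\ref{con:kernel}, there are integers $p>0$ and $q$ with $w^{-p}=\zeta^q$ in $\pi_1(R^\circ)$. By Remark~\ref{rem:crit}, the map $\psi_i$ meets the discriminant transversally in $\delta_i$ points. Taking winding numbers of an equation of the discriminant gives
\begin{equation}\label{eq:delta}
p\,\delta_2=q\,\delta_1.
\end{equation}
In particular, $q>0$.

Let $E\subset\bC$ be a large closed disc. The relation $w^{-p}=\zeta^q$ yields a differentiable map $g:S^2\to R_d$ and $p+q$ disjoint discs in $S^2$ with the following properties.
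\begin{enumerate}
\item On each of the first $p$ discs, $g$ is a copy of $\psi_2|_E$.
\item On each of the other $q$ discs, $g$ is a copy of $\psi_1|_E$, with the orientation of $E$ reversed.
\item The complement of the discs is mapped to $R^\circ$.
\end{enumerate}
View $g$ as a section of the pull-back of $\sO_G(d)$ to $G\times S^2$. It is transversal to the zero section, because $N_1$ and $N_2$ are smooth. Its zero set $N$ is a closed oriented $12$-manifold. The section extends to a transversal section over the product of $G$ with the $3$-ball. Hence $N$ is an oriented boundary, and $\sigma(N)=0$.

Now replace each of the pieces $N_i|_E$ of $N$ by the part of $N_i$ that lies over the complementary disc in $\bP^1$, with the opposite orientation. The two parts have the same boundary. We obtain a closed oriented manifold $N'$. All singular fibres have been removed, so $N'$ is a fibre bundle over $S^2$. The signature is multiplicative for bundles with simply connected base, \cite{CHS57}, and thus $\sigma(N')=0$. By Novikov additivity,
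\begin{equation}\label{eq:sigma}
0=\sigma(N)-\sigma(N')=p\,\sigma_2-q\,\sigma_1.
\end{equation}
Equations \eqref{eq:delta} and \eqref{eq:sigma} give the claim.
\end{proof}

\subsection{Computation of the invariants}

\begin{prop}\label{prop:numbers}
If $d$ is sufficiently large, then $\delta_1\sigma_2\neq\delta_2\sigma_1$.
\end{prop}

\begin{proof}
The class of $T_S$ in $K$-theory is the pull-back of $T_G+\sO_G(1)-\sO_G(d)$ under the map $S\to G$, which has degree $d$. The hyperplane class of $S$ is the pull-back of $H$. Fact~\ref{fact:pencil} thus gives
\begin{align*}
\delta_1&=\int_G\frac{c(G)}{(1+dH)^2}=35d^6-150d^5+O(d^4),\\
\delta_2&=d\int_G\frac{c(G)}{(1+dH)(1+H)}=5d^7-20d^6+O(d^5).
\end{align*}
Let $c=-17/315$ be the coefficient of $x^7$ in the odd power series $\tanh x$. Since $1-\tanh^2x$ is the derivative of $\tanh x$, Fact~\ref{fact:pencil} also gives
\begin{align*}
\sigma_1&=\int_GL(G)\,\bigl(1-\tanh^2(dH)\bigr)=35c\,d^6+O(d^4),\\
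\sigma_2&=\int_GL(G)\,\frac{\tanh (dH)}{\tanh H}\,(1-\tanh^2H)=5c\,d^7+O(d^5).
\end{align*}
The next-to-leading terms are absent here because $\sigma_1$ is even in $d$ and $\sigma_2$ is odd. It follows that
$$
\frac{\delta_2}{\delta_1}=\frac d7+\frac{2}{49}+O(d^{-1}),\qquad\text{whereas}\qquad \frac{\sigma_2}{\sigma_1}=\frac d7+O(d^{-1}).
$$
The two ratios differ for large $d$.
\end{proof}

\subsection{End of proof of Theorem~\ref{thm:main}}

Assertion (1) was shown in Proposition~\ref{prop:component}. Assertion (2) follows from Propositions~\ref{prop:compare} and \ref{prop:numbers}. The group $\pi_1(\sM)$ acts on $\sT$ with finite stabilizers, so all orbits of $w$ are infinite.

Let $\widetilde R$ be the universal cover of $R^\circ$. The natural map $\widetilde R\to\sT$ is surjective and equivariant. It remains to show that bounded holomorphic functions on $\widetilde R$ are $w$-invariant. For $x\in\widetilde R$, set
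$$
\rho(x):=\sup\bigl\{\,|h(wx)-h(x)|\ :\ h\in\sO(\widetilde R),\ |h|<1\,\bigr\}.
$$
This function is bounded, and it is continuous by Cauchy's estimates. As a continuous supremum of plurisubharmonic functions, it is plurisubharmonic. Since $w$ is central, $\rho$ is invariant under $\pi_1(R^\circ)$ and descends to $R^\circ$. A bounded plurisubharmonic function on $R^\circ$ extends to the vector space $R_d$. Hence $\rho$ is constant.

The restriction of $\psi_2$ to a punctured neighbourhood of $\infty$ lifts to a holomorphic map $\widetilde\psi$ from the upper half plane to $\widetilde R$, and the points $\widetilde\psi(\tau)$ and $\widetilde\psi(\tau+1)$ differ by $w$. The hyperbolic distance between $\tau$ and $\tau+1$ tends to zero as $\operatorname{Im}\tau\to\infty$. By the Schwarz--Pick lemma, so does $\rho(\widetilde\psi(\tau))$. Therefore $\rho=0$, which proves (3).

Composing with linear functionals, we see that every bounded holomorphic map from $\sT$ to a Banach space is constant on the orbits of $w$. \qed

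\subsection{End of proof of Theorem~\ref{thm:line}}

Let $\widehat C\to C$ be the double cover $y^2=\Phi$, and let $f:X\to\bP^2$ be the family of preimages $X_a\subset\widehat C$ of the hyperplanes $H_a$. It is a family of Cartier divisors, hence flat. For $a\in Y^\circ$, we have $X_a=X_{\varphi(a)}$. The position of $\Delta$ is described in Lemma~\ref{lem:trans}. Surjectivity on fundamental groups follows from Lemma~\ref{lem:onto} and Consequence~\ref{con:kernel}.

Let $a\in W$. Then $C\cap H_a$ is the cone over a smooth hyperplane section of $G$, which is a projectively normal Fano fivefold with anticanonical class $4H$. The vertex is a Gorenstein singular point. Blowing it up gives a resolution with discrepancy $3$, so the singularity is canonical. The cover $X_a$ has two such points. By Lemma~\ref{lem:trans}, it has at most one further singular point, which is an ordinary double point. By adjunction, $K_{X_a}$ is the pull-back of $\sO(k-5)$ and is thus ample. This proves (2).

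Suppose that a curve in $Y^\circ$ is contracted by the moduli map. Its closure in $\bP^2$ meets $W$. After a finite base change, the family over this curve is a product. It then has a smooth stable limit at a point over $W$, and a singular one by (2). This contradicts the uniqueness of stable limits, \cite{Kol23}. The moduli map is therefore quasi-finite. \qed

\section{Application of Theorem~\ref*{thm:main} to higher dimensions and to period maps}\label{sec:appl}

Examples in all larger dimensions are obtained by taking products. We use the following theorem, where $\overline\sM(Z)$ denotes the connected component of the moduli stack of stable varieties that contains $Z$.

\begin{thm}[Moduli of products, \cite{BHPS13}]\label{thm:products}
If $Z$ and $Z'$ are stable varieties, then taking products defines a finite \'etale cover $\overline\sM(Z)\times\overline\sM(Z')\to\overline\sM(Z\times Z')$. \qed
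\end{thm}

\begin{cor}[No Bers embedding in dimension six or more]\label{cor:alln}
For every $n\geq6$, the moduli stack of canonically polarized $n$-folds has a smooth connected component whose universal cover is a Kobayashi hyperbolic Stein manifold that is not Carath\'eodory hyperbolic.
\end{cor}

\begin{proof}
A product is smooth exactly if its factors are. By Theorem~\ref{thm:products}, the stack $\sM\times(\sM_2)^{n-6}$ is therefore a finite \'etale cover of a connected component of the moduli stack of canonically polarized $n$-folds. The universal cover of this component is the product of $\sT$ with $n-6$ copies of the Teichm\"uller space of genus two. Now apply Theorem~\ref{thm:main}.
\end{proof}

It is well known that the cohomology of the fibres may fail to detect a degeneration; see \cite{CvS18} and the examples recalled there. A loop that acts trivially on the cohomology of the fibres can often be detected by an auxiliary variation of Hodge structure, as in the work of Carlson and Toledo \cite{CT99}. For the degeneration along $W$, every such variation has finite local monodromy.

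\begin{cor}[No proper period map]\label{cor:period}
Let $\sM$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item The element $w$ has finite order in every finite-dimensional semisimple complex representation of $\pi_1(\sM)$. In particular, each of these representations has infinite kernel.
\item Let $M\to\sM$ be a finite \'etale cover by a connected variety. Then no polarizable integral variation of Hodge structure on $M$ has a proper period map.
\end{enumerate}
\end{cor}

\begin{proof}
The discriminant is irreducible, so $H_1(R^\circ,\bZ)=\bZ$. The loop $\zeta^2$ has class $2\delta_1\neq0$ in this group and is trivial in $\pi_1(\sM)$. Hence $\pi_1(\sM)$ has finite abelianization. By Schur's lemma, $w$ acts as a scalar in each irreducible representation. The determinant of the representation has finite order, so the scalar is a root of unity. This proves (1).

For (2), take the punctured disc around $\ell\cap W$ in the line $\ell$. A finite cover of it lifts to $M$, and the loop around the puncture is a power $w^m$, which is central in $\pi_1(M)$. The monodromy representation of a polarizable integral variation is semisimple, and its local monodromies are quasi-unipotent, \cite{Sch73}. Thus $w^m$ acts on each irreducible summand as a scalar, and this scalar is a root of unity. After a further finite cover of the disc, the monodromy is trivial, and the period map extends across the puncture by Griffiths' extension theorem, see \cite{Sch73}. But the stable limit at the puncture is singular by Theorem~\ref{thm:line}. The image of the disc therefore leaves every compact subset of $M$ as one approaches the puncture, and the period map is not proper.
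\end{proof}

\end{document}
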